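\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Gm{{\mathbb G}_{\rm m}}
\def\cO{{\mathcal O}}
\def\Qbar{\overline{\Q}}
\def\Reg{{\rm Reg}}
\def\Disc{{\rm Disc}}
\def\Gal{{\rm Gal}}
\def\Frac{{\rm Frac}}
\def\ind{{\rm ind}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\begin{document}

\title{On the density of number fields satisfying Leopoldt's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be any prime. We prove that Leopoldt's conjecture at $p$ holds for $100\%$ of the primitive number fields of any given degree and signature, when these fields are ordered by their regulators. More precisely, the number of such fields of regulator at most $X$ grows faster than every power of $X$, while at most $(pX)^c$ of them can violate the conjecture, where $c$ depends only on the degree. As a consequence, $100\%$ of these fields satisfy the conjecture simultaneously at all primes up to a fixed power of the discriminant.

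The proof rests on a bound, polynomial in the logarithmic height and uniform in $p$, for the algebraic points of a torus whose $p$-adic logarithms satisfy a given polynomial equation.
\end{abstract}

\section{Introduction}

Let $K$ be a number field of degree $n$ and signature $(r_1,r_2)$, with regulator $\Reg(K)$ and fundamental units $\varepsilon_1,\ldots,\varepsilon_r$, where $r=r_1+r_2-1$. For a prime $p$, let $\sigma_1,\ldots,\sigma_n$ be the embeddings of $K$ into $\C_p$, and let $\log$ denote the $p$-adic logarithm. {\it Leopoldt's conjecture} \cite{Le} for $K$ at $p$ asserts that the $r\times n$ matrix $(\log\sigma_j\varepsilon_i)$ has rank $r$.

We call $K$ {\it primitive} if its only proper subfield is $\Q$. Every field of prime degree is primitive. So is every {\it $S_n$-field}, i.e., every field of degree $n$ whose Galois closure has group $S_n$. When $r\geq1$, only finitely many primitive fields of a given signature have regulator below a given bound (see Section~5). We may therefore order them by regulator, as Sarnak \cite{Sa} did for real quadratic orders.

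Our first result is the following:

\begin{theorem}\label{density}
Fix a prime $p$ and a signature $(r_1,r_2)$ with $r\geq 1$. When the isomorphism classes of primitive number fields of this signature are ordered by their regulators, a density of $100\%$ satisfy Leopoldt's conjecture at $p$. The same is true for $S_n$-fields.
\end{theorem}

Leopoldt's conjecture was proven for abelian extensions of $\Q$ and of imaginary quadratic fields by Brumer \cite{Br}, following Ax \cite{Ax1}. Transcendence methods give some further fields with complex places \cite{EKW,La}, and Waldschmidt \cite{Wa} showed that the rank of the matrix above is always at least $r/2$. To our knowledge, the conjecture remains open for totally real cubic fields.

A second approach is through congruences. It applies to $p$-rational fields \cite{MN}, and to parametrized families whose parameters satisfy suitable conditions, as in the work of Buchmann and Sands \cite{BS}. Ferri and Johnston \cite{FJ} constructed, for any finite set of primes, infinitely many totally real $S_3$-extensions of $\Q$ satisfying the conjecture at those primes. These results concern specially chosen fields. In Theorem~\ref{density} no local condition is imposed, and no explicit units are required.

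We deduce Theorem~\ref{density} from a much stronger bound on the exceptions. A field that violates the conjecture passes this property on to all its extensions. We therefore say that $K$ is a {\it minimal exception at $p$} if the conjecture at $p$ fails for $K$ but holds for every proper subfield of $K$. Any primitive exception is minimal.

\begin{theorem}\label{count}
For each $n$ there is a constant $c=c(n)$ such that, for every prime $p$ and every $X\geq1$, at most $(pX)^c$ number fields of degree $n$ and regulator at most $X$ are minimal exceptions at $p$.
\end{theorem}

By comparison, the number of $S_n$-fields of signature $(r_1,r_2)$ and regulator at most $X$ exceeds $\exp(c'X^{1/r})$ for some $c'>0$ and all large $X$ (Proposition~\ref{many}). Since Theorem~\ref{count} is uniform in $p$, we can let the prime grow with the field:

\begin{corollary}\label{allp}
For each $n$ there is a constant $\kappa>0$ such that, in each family of Theorem~$\ref{density}$, a density of $100\%$ of the fields $K$ satisfy Leopoldt's conjecture at every prime $p\leq|\Disc(K)|^\kappa$.
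\end{corollary}

The usual consequences of the conjecture also hold with density one:

\begin{corollary}\label{zp}
Fix a prime $p$. In each family of Theorem~$\ref{density}$:
\begin{itemize}
\item[\rm (a)] A density of $100\%$ of the fields have exactly $r_2+1$ independent $\Z_p$-extensions.
\item[\rm (b)] If $r_2=0$, then for a density of $100\%$ of the fields, the $p$-adic zeta function has a simple pole at $s=1$.
\end{itemize}
\end{corollary}

In a family with explicit units, the number of exceptions is at most a power of a logarithm. For example:

\begin{corollary}\label{cubic}
There is an absolute constant $c$ such that, for every prime $p$ and every $Y\geq3$, the totally real cubic field defined by $x^3-t^2x+1$ satisfies Leopoldt's conjecture at $p$ for all but at most $(p\ln Y)^c$ of the integers $t$ with $2\leq t\leq Y$.
\end{corollary}

We do not obtain a density statement for fields ordered by discriminant. In that ordering a typical regulator is expected to be about $|\Disc(K)|^{1/2}$, and our exponent $c(n)$ is far too large to be useful.

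Theorem~\ref{count} comes from a general statement about $p$-adic logarithms. Fix embeddings of $\Qbar$ into $\C_p$ and into $\C$. Let $|\cdot|$ be the absolute value on $\C_p$ with $|p|=1/p$, and for $x\in\C_p^N$ put $\|x-1\|=\max_j|x_j-1|$. Let $h$ denote the absolute logarithmic Weil height. By a {\it monomial hypersurface} in $\Gm^N$ we mean a set $\{x:x_1^{a_1}\cdots x_N^{a_N}=b\}$, where $a\in\Z^N$ is nonzero and $b\in\Qbar^\times$.

\begin{theorem}\label{points}
Let $f\in\Z[Z_1,\ldots,Z_N]$ be a nonzero polynomial of degree at most $e$, and let $d,H\geq1$. Then the points $u\in\Gm^N(\Qbar)$ satisfying
\begin{equation}\label{defS}
[\Q(u):\Q]\leq d,\quad \max_j h(u_j)\leq H,\quad \|u-1\|\leq p^{-5},\quad f(\log u_1,\ldots,\log u_N)=0
\end{equation}
lie on at most $cH^c$ monomial hypersurfaces, where $c$ depends only on $N$, $e$, and $d$.
\end{theorem}

Theorem~\ref{points} belongs to the line of work begun by Bombieri--Pila \cite{BP} and Pila--Wilkie \cite{PW}. Over $\Q_p$, Cluckers, Comte, and Loeser \cite{CCL} proved bounds of the form $\exp(o(H))$ for general subanalytic sets; see also Binyamini and Kato \cite{BK}. Over the reals, bounds polynomial in $H$ were proven for restricted elementary functions by Binyamini and Novikov \cite{BN}. We follow their plan of lowering the dimension one step at a time by means of Weierstrass division, and we construct auxiliary polynomials by the box principle, as Wilkie does in \cite{Wi}. The main additional ingredient is a $p$-adic zero estimate that is polynomial in the degree. It combines the estimates on annuli of Katz, Rabinoff, and Zureick-Brown \cite{KRZB} with the use of differential operators, in the spirit of Balakrishnan and Dogra \cite{BD}.

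We prove the zero estimate for curves in Section~2, and extend it to varieties of any dimension in Section~3. Theorem~\ref{points} is proven in Section~4. In Section~5, we recall some facts about units and construct many fields of small regulator. We then prove Theorems~\ref{density} and \ref{count} in Section~6, and the corollaries in Section~7.

\section{Zeros of polynomials in logarithms on a curve}

In Sections~2--4, we fix $f$ as in Theorem~\ref{points} and write
$$g(x)=f(\log x_1,\ldots,\log x_N),$$
which is analytic for $\|x-1\|<1$. In these sections, implied constants depend only on $N$, $e$, and $d$. The degree of a subvariety of $\Gm^N$ is that of its closure in $\P^N$. The goal of this section is:

\begin{proposition}\label{curve}
Let $C\subset\Gm^N$ be an irreducible curve over $\C_p$ of degree $\delta$. Then the restriction of $g$ to $C$ has $O(\delta^8)$ isolated zeros with $\|x-1\|\leq p^{-3}$.
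\end{proposition}

Call a radius $\rho>0$ {\it generic} if $\rho\notin p^{\Q}$. Let $\varphi=\sum c_nz^n$ be a nonzero analytic function on an open annulus around a generic radius $\rho$. Exactly one $n$ maximizes $|c_n|\rho^n$, and we denote it by $\ind_\rho(\varphi)$. This {\it index} is additive on products. A meromorphic function is analytic near any generic radius, so its index is defined too.

We first need a form of Rolle's theorem (compare \cite[\S4]{KRZB}).

\begin{lemma}\label{rolle}
Let $\varphi$ be a nonconstant analytic function on an open annulus containing the generic radii $\rho<\rho'$, where $\rho'/\rho\geq p^\eta$ and $\eta>0$. Put $m=\ind_{\rho'}(z\,d\varphi/dz)$. Then
$$\ind_\rho(\varphi)\leq 2\max(m,0)+16\eta^{-2}.$$
\end{lemma}

\begin{proof}
Let $n=\ind_\rho(\varphi)$. We may assume that $n>2\max(m,0)$. By definition,
$$|c_n|\rho^n\geq|c_m|\rho^m\quad\mbox{and}\quad |mc_m|\rho'^m\geq|nc_n|\rho'^n,$$
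with $c_m,c_n\neq0$. The $p$-adic absolute value of $m/n$ is at most $n$, so multiplying these inequalities gives $(\rho'/\rho)^{n-m}\leq n$. Hence $2^{\eta n/2}\leq n\leq 2^{2\sqrt n}$, and $n\leq16\eta^{-2}$.
\end{proof}

Let $Y$ be a smooth projective connected curve of genus $\gamma$ over $\C_p$. If $a,w\in\C_p(Y)$ and $w$ is nonconstant, then counting the poles of $da$ and the zeros of $dw$ gives
\begin{equation}\label{degder}
\deg(da/dw)\leq 2\deg a+2\deg w+2\gamma.
\end{equation}

\begin{lemma}\label{index}
Let $z$ be a coordinate on an open annulus in the analytification $Y^{\rm an}$, let $\rho$ be a generic radius of this annulus, and let $a\in\C_p(Y)^\times$.
\begin{itemize}
\item[\rm (a)] We have $-\deg a\leq\ind_\rho(a)\leq\deg a$.
\item[\rm (b)] If $a$ is nonconstant, then $\ind_\rho(z\,da/dz)\leq 2\deg a+6\gamma+3$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Replacing $a$ by $1/a$ if necessary, we may suppose that $n=\ind_\rho(a)>0$. Choose $\rho_1\in p^\Q$ so close to $\rho$ that the term $c_nz^n$ of $a$ is still strictly dominant at $\rho_1$. If $|b|=|c_n|\rho_1^n$, then the Newton polygon shows that $a-b$ has $n$ zeros with $|z|=\rho_1$. Thus $n\leq\deg a$.

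(b) The Riemann--Roch space of a divisor of degree $2\gamma+1$ has dimension $\gamma+2$. Its nonzero elements have at least $\gamma+2$ distinct indices. Indeed, if some element has index $n$, then the condition $c_n=0$ defines a subspace of codimension one in which the index $n$ does not occur, and we continue in that subspace. By (a) applied to quotients, any two of these indices differ by at most $2\gamma+1$. Two of them are therefore consecutive, and so there is a function $w$ with $\deg w\leq2\gamma+1$ and $\ind_\rho(w)=1$.

The linear term of $w$ remains dominant in $z\,dw/dz$, so this function also has index $1$. Since $z\,da/dz=(da/dw)(z\,dw/dz)$, the claim follows from (a) and (\ref{degder}).
\end{proof}

Now let $Y$ be the smooth projective model of $C$. Then $\gamma\leq\delta^2$ and $\deg x_j\leq\delta$. We may assume that $x_1$ is nonconstant on $Y$, and we put $\partial=d/dx_1$. Although $g$ is transcendental, it is killed by a short chain of algebraic operators:

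\begin{lemma}\label{chain}
There are functions $a_1,\ldots,a_k\in\C_p(Y)^\times$, with $k=O(1)$ and $\deg a_i=O(\delta^2)$, such that the recursion
$$g_0=g,\qquad g_i=\partial(g_{i-1}/a_i)$$
ends with $g_k=0$.
\end{lemma}

\begin{proof}
Extend $\partial$ to the polynomial ring $\C_p(Y)[Z_1,\ldots,Z_N]$ by setting $\partial Z_j=\partial x_j/x_j$. List the monomials in the $Z_j$ of degree at most $e$ as $m_1,m_2,\ldots$, in order of nondecreasing degree. We construct differential operators $L_i$ with coefficients in $\C_p(Y)$ such that $L_i$ kills $m_1,\ldots,m_i$, starting with $L_0=1$.

Given $L_{i-1}$, put $a_i=L_{i-1}m_i$. Each translation $Z\mapsto Z+b$, with $b\in\C_p^N$, commutes with $L_{i-1}$ and changes $m_i$ by a $\C_p$-linear combination of earlier monomials. Thus $a_i$ is invariant under all translations, and so $a_i\in\C_p(Y)$. We set $L_i=L_{i-1}$ if $a_i=0$, and $L_i=\partial\circ a_i^{-1}\circ L_{i-1}$ otherwise.

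Each $a_i$ is obtained from the $x_j$ by $O(1)$ field operations and applications of $\partial$. Hence $\deg a_i=O(\delta^2)$ by (\ref{degder}). The last operator kills $f$, and the substitution $Z_j\mapsto\log x_j$ commutes with $\partial$. The lemma follows on discarding those $a_i$ that vanish.
\end{proof}

\noindent{\bf Proof of Proposition~\ref{curve}:}
Choose a set $\Sigma\subset Y(\C_p)$ of $O(\delta^2)$ points, and of at least three, containing the zeros and poles of $dx_1$, of the $a_i$, and of those $x_j-1$ that are not identically zero. By stable reduction of the marked curve $(Y,\Sigma)$ (see \cite[\S\S3--4]{BPR}), we can remove $O(\delta^2)$ points from the Berkovich space $Y^{\rm an}\setminus\Sigma$ so that what remains is a disjoint union of open discs and of $O(\delta^2)$ open annuli. Here punctured discs are counted as annuli.

Consider the continuous function $\nu=\|x-1\|$. On each disc it is constant, and equal to its value at one of the removed points. On each annulus, with coordinate $z$, every nonzero $x_j-1$ is a unit. Hence $|x_j-1|=|b_j||z|^{n_j}$ for some $b_j\in\C_p^\times$, where $-\delta\leq n_j\leq\delta$ by Lemma~\ref{index}(a). Thus $\ln\nu$ is a piecewise linear function of $\ln|z|$ with at most $N$ pieces.

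The function $\nu$ takes $O(\delta^2)$ values at the removed points, on $\Sigma$, and at the corners of these piecewise linear functions. Choose an interval $(\alpha,\beta)\subset(p^{-3},p^{-1})$ that contains none of these values and satisfies $\ln(\beta/\alpha)\gg\delta^{-2}\ln p$. Then $\{\alpha<\nu<\beta\}$ is a disjoint union of $O(\delta^2)$ annuli $\mathcal A$. On each of them, $\nu$ takes every value in $(\alpha,\beta)$, and after inverting $z$ if necessary we have $\nu=|b||z|^n$ with $1\leq n\leq\delta$.

Choose generic numbers $\lambda_0<\cdots<\lambda_k$ in $(\alpha,\beta)$ with $\ln(\lambda_i/\lambda_{i-1})\gg\delta^{-2}\ln p$. On each $\mathcal A$ they correspond to generic radii $\rho_0<\cdots<\rho_k$, with $\rho_i/\rho_{i-1}\geq p^\eta$ for some $\eta\gg\delta^{-3}$. The functions $g_i$ are analytic on $\mathcal A$. We claim that
\begin{equation}\label{indbound}
\ind_{\rho_i}(g_i)\leq O(\delta^6)\quad\mbox{whenever $g_i$ is not identically zero on $\mathcal A$.}
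\end{equation}
We use descending induction, the case $i=k$ being vacuous. Suppose that $g_{i-1}\neq0$ on $\mathcal A$. If $g_i=0$, then $g_{i-1}$ is a constant multiple of $a_i$, and Lemma~\ref{index}(a) applies. Otherwise $\varphi=g_{i-1}/a_i$ is nonconstant, and
$$z\,d\varphi/dz=g_i\cdot z\,dx_1/dz$$
has index at most $O(\delta^6)$ at $\rho_i$, by induction and Lemma~\ref{index}(b). Lemmas~\ref{rolle} and \ref{index}(a) then give (\ref{indbound}) for $i-1$.

Finally, let $U=\{\nu\leq\lambda_0\}$. This compact domain contains all the points to be counted, and it has one boundary point in each $\mathcal A$. An isolated zero of $g$ lies in a connected component of $U$ on which $g$ is not identically zero. By the non-archimedean Poincar\'e--Lelong formula \cite[Prop.~3.3.15]{Th}, the number of zeros in such a component is the sum of the outward slopes of $\ln|g|$ at its boundary points. These slopes are the indices $\ind_{\rho_0}(g)$. By (\ref{indbound}), the total is $O(\delta^2\cdot\delta^6)$. {$\Box$ \vspace{2 ex}}

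\section{Zeros on varieties of higher dimension}

The zeros of $g$ on an $m$-dimensional variety should behave like an analytic set of dimension $m-1$. The next proposition makes this precise, with constants polynomial in the degree.

\begin{proposition}\label{generators}
Let $W\subset\Gm^N$ be an irreducible subvariety over $\Qbar$, of dimension $m\geq1$ and degree $\delta$, that lies in no monomial hypersurface. Let $S\subset W(\Qbar)$ be a finite set of zeros of $g$ with $\|x-1\|\leq p^{-5}$. Then there is a finite extension of $\Q_p$, with ring of integers $\cO$, such that for every integer $T\geq1$ the image of the evaluation map
$$\Z[x_1,\ldots,x_N]\to(\cO/p^T)^S$$
lies in an $\cO$-submodule generated by $O(\delta^{N+8}T^{m-1})$ elements.
\end{proposition}

We shall use the following theorem of Ax \cite[Thm.~3]{Ax2}.

\begin{lemma}\label{ax}
Let $\mathcal F$ be a field of characteristic zero with derivations $\partial_1,\ldots,\partial_m$, and let $\mathcal C$ be their common field of constants. Let $x_1,\ldots,x_N\in\mathcal F^\times$ and $z_1,\ldots,z_N\in\mathcal F$ satisfy $\partial_iz_j=\partial_ix_j/x_j$. If no nontrivial product $x_1^{a_1}\cdots x_N^{a_N}$ with $a\in\Z^N$ lies in $\mathcal C$, then $\mathcal C(x,z)$ has transcendence degree at least $N+{\rm rank}(\partial_iz_j)$ over $\mathcal C$.
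\end{lemma}

\noindent{\bf Proof of Proposition~\ref{generators}:}
We may assume that $S$ is nonempty.

\medskip\noindent
{\it Step $1$: A finite projection.} Let $k$ be a finite extension of $\Q_p$ over which $W$ and the points of $S$ are defined. Let $\cO$ be its ring of integers and $\varpi$ a uniformizer. Write $x_j=1+p^3y_j$, let $\mathfrak a\subset\cO[y]$ be the ideal of polynomials vanishing on $W$, and put
$$R=\cO[[y]]/\mathfrak a\cO[[y]].$$
The $\cO$-algebra maps $R\to\Qbar_p$ correspond to the points of $W(\Qbar_p)$ with $\|x-1\|<p^{-3}$. We call these the {\it points of $R$}. Since $\log x_j\in\Z_p[[y]]$, we may regard $g$ as an element of $R$.

The ring $R$ is the completion of an excellent local domain of dimension $m+1$, so it is reduced and equidimensional of that dimension \cite[\S\S31--32]{Ma}. After enlarging $k$, we can find $\cO$-linear forms $t_1,\ldots,t_m$ in $y$ such that $\varpi,t_1,\ldots,t_m$ is a system of parameters. Then $R$ is finite over $\Lambda=\cO[[t]]$, and $R=\Lambda[y]$ by Nakayama's lemma. By dimension, $\Lambda$ injects into $R/\mathfrak q$ for each minimal prime $\mathfrak q$, so $R$ is torsion-free over $\Lambda$.

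The algebra $R\otimes_\Lambda\Frac(\Lambda)$ is a quotient of $k(W)\otimes_{k(t)}\Frac(\Lambda)$, so its dimension is at most $[k(W):k(t)]\leq\delta$. As $\Lambda$ is integrally closed, the characteristic polynomial of an element of $R$ has coefficients in $\Lambda$. Applying this to each $y_j$, we obtain
\begin{equation}\label{span}
R=\sum_{0\leq\alpha_1,\ldots,\alpha_N<\delta}\Lambda\, y^\alpha.
\end{equation}

\medskip\noindent
{\it Step $2$: The norm of $g$.} Let $\mathfrak q$ be a minimal prime of $R$ and let $\mathcal F=\Frac(R/\mathfrak q)$. Since completion is flat, $k(W)$ embeds in $\mathcal F$. The derivations $\partial_i=\partial/\partial t_i$ extend to $\mathcal F$, and their field of constants $\mathcal C$ is algebraic over $k$. They map $R/\mathfrak q$ into a finitely generated module, so they are continuous, and $z_j=\log x_j$ satisfies $\partial_iz_j=\partial_ix_j/x_j$. The matrix $(\partial_iz_j)$ has rank $m$, because the $t_i$ are affine-linear functions of $x$.

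No nontrivial monomial in the $x_j$ lies in $\mathcal C$, by our hypothesis on $W$. The field $\mathcal C(x)$ has transcendence degree $m$ over $\mathcal C$. Lemma~\ref{ax} therefore shows that the $z_j$ are algebraically independent. In particular, $g\neq0$ in $\mathcal F$.

It follows that the norm $F\in\Lambda$ of $g$ is nonzero. By the Cayley--Hamilton theorem, $F\in gR$. Conversely, if $g$ lies in no prime of $R$ above a prime $\mathfrak p$ of $\Lambda$, then $g$ is a unit in $R_{\mathfrak p}$, and $F$ is a unit in $\Lambda_{\mathfrak p}$. Thus the zeros of $F$ are exactly the projections of the points of $R$ at which $g$ vanishes.

\medskip\noindent
{\it Step $3$: The Weierstrass degree.} Put $s=t/p$, so that $\Lambda$ is contained in the ring $\cO\langle s\rangle$ of restricted power series. After enlarging $k$ and making a change of variables in ${\rm GL}_m(\cO)$, we may apply the Weierstrass preparation theorem \cite[\S5.2]{BGR}. It expresses $F$ as a unit of $k\langle s\rangle$ times a monic polynomial in $\cO\langle s_1,\ldots,s_{m-1}\rangle[s_m]$. Let $F_0$ be the product of the distinct monic irreducible factors of this polynomial, and let $\mu$ be its degree in $s_m$. Then $F_0$ lies in the same ring, has nonzero discriminant, and has the same zeros as $F$ in the closed unit polydisc.

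We claim that $\mu=O(\delta^8)$. Specialize $s_1,\ldots,s_{m-1}$ to integers of $\Qbar_p$ at which the discriminant does not vanish. This gives a line $\ell$ on which $F$ has exactly $\mu$ distinct zeros in the closed unit polydisc. By Step~2, they lift to $\mu$ distinct points of $R$ at which $g=0$.

These points lie on the inverse image of $\ell$ in $W$, which is cut out by $m-1$ linear equations. Each component through one of them has dimension at least $1$. The dimension is exactly $1$, because the projection has finite fibers on the points of $R$. For the same reason, and because $F$ has only finitely many zeros on $\ell$ in the polydisc, our points are isolated zeros of $g$ on these curves. The degrees of the curves sum to at most $\delta$, so Proposition~\ref{curve} proves the claim.

\medskip\noindent
{\it Step $4$: Division.} By Weierstrass division, each element of $\Lambda$ is congruent modulo $F_0$ to a sum $\sum_{i<\mu}b_is_m^i$, with $b_i\in\cO\langle s_1,\ldots,s_{m-1}\rangle$. On $S$ we have $F_0=0$ and $|s_j|\leq1/p$ for all $j$. Modulo $p^T$, we may thus discard the terms of $b_i$ of degree at least $T$. By (\ref{span}), the image of the evaluation map lies in the $\cO$-span of the functions
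$$y^\alpha s_1^{\beta_1}\cdots s_{m-1}^{\beta_{m-1}}s_m^i\qquad(0\leq\alpha_j<\delta,\ \ 0\leq\beta_j<T,\ \ 0\leq i<\mu).$$
There are $\delta^N\mu T^{m-1}$ of these. {$\Box$ \vspace{2 ex}}

\section{Algebraic points of bounded height}

We now construct a polynomial that is so small at the points (\ref{defS}) on a given variety that it must vanish at all of them.

\begin{lemma}\label{aux}
Let $W$ be as in Proposition~$\ref{generators}$. Then there is a polynomial $P\in\Z[x_1,\ldots,x_N]$ of degree $O(\delta^{N+8}H^N)$ that vanishes at every point of $W$ satisfying $(\ref{defS})$, but does not vanish identically on $W$.
\end{lemma}

\begin{proof}
The set $S$ of these points is finite, by Northcott's theorem. Let $E$ be the compositum of all extensions of $\Q_p$ of degree at most $d$. Then $S\subset\cO_E^N$. Moreover, $[E:\Q_p]$ is bounded in terms of $d$ alone, since these extensions are tame when $p>d$.

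For $T\geq1$, let $M_T\subset(\cO_E/p^T)^S$ be the $\cO_E$-module spanned by the values of the polynomials in $\Z[x]$. We may assume that the ring $\cO$ of Proposition~\ref{generators} contains $\cO_E$. Then $M_T\otimes_{\cO_E}\cO$ is a submodule of a module with at most $AT^{m-1}$ generators, where $A=O(\delta^{N+8})$ is a positive integer. Since $\cO$ is a discrete valuation ring, $M_T\otimes_{\cO_E}\cO$ needs at most that many generators, and hence so does $M_T$. Therefore
$$\#M_T\leq p^{[E:\Q_p]AT^m}.$$
We choose
$$\tau=\lceil4dNH\rceil,\qquad D=[E:\Q_p]A\tau^m,\qquad T=\tau D,$$
so that $\#M_T\leq(p^D)^{D^m}$.

Select $m$ of the coordinates that are algebraically independent on $W$. Consider the polynomials in these coordinates that have degree less than $D$ in each variable and integer coefficients in $[0,p^D]$. There are $(p^D+1)^{D^m}$ of them, so two have the same image in $M_T$. Their difference $P$ has degree at most $mD$, does not vanish identically on $W$, and satisfies $|P(u)|\leq p^{-T}$ for all $u\in S$.

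A nonzero algebraic number $\beta$ of degree at most $d$ satisfies $\ln|\beta|\geq-d\,h(\beta)$. So if $P(u)\neq0$ for some $u\in S$, then
$$\tau D\ln p\ \leq\ d\,(m\ln D+D\ln p+mDH)\ \leq\ dD\Bigl(1+\frac{2NH}{\ln2}\Bigr)\ln p\ <\ 4dNHD\ln p.$$
This contradicts the choice of $\tau$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{points}:}
We maintain a finite collection of irreducible varieties whose union contains the points (\ref{defS}), beginning with $\Gm^N$. In each round, we replace every member $W$ that lies in no monomial hypersurface by the irreducible components of $W\cap\{P=0\}$, where $P$ is given by Lemma~\ref{aux}. These components have smaller dimension, and by B\'ezout's theorem their degrees sum to $O((\deg W)^{N+9}H^N)$.

A point lies in a monomial hypersurface, so after $N$ rounds every member does. The sum of the degrees, and hence the number of members, is then at most $cH^c$. {$\Box$ \vspace{2 ex}}

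\section{Number fields of small regulator}

From now on, implied constants depend only on the degrees of the fields concerned. We begin by recalling the reduction theory of units.

\begin{lemma}\label{units}
Let $L$ be a number field and let $\Gamma\subset\cO_L^\times$ be a subgroup of rank $N\geq1$. Then $\Gamma$ has a basis $u_1,\ldots,u_N$ modulo torsion such that
$$h(u_k)\gg1\quad\mbox{and}\quad h(u_1^{a_1}\cdots u_N^{a_N})\gg\max_k|a_k|_\infty\,h(u_k)\quad\mbox{for all }a\in\Z^N.$$
If $\Gamma=\cO_L^\times$, then moreover $h(u_1)\cdots h(u_N)\asymp\Reg(L)$.
\end{lemma}

\begin{proof}
On units, $h$ is a constant multiple of the $\ell^1$-norm of the logarithmic embedding. By Northcott's theorem it is bounded below on units of infinite order. A Minkowski-reduced basis of the resulting lattice has the stated properties.
\end{proof}

Let $K$ have unit rank $r\geq1$ and regulator at most $X$. Lemma~\ref{units} has three consequences:
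\begin{itemize}
\item[(U1)] The field $K$ has a system of fundamental units of height $O(X)$.
\item[(U2)] For $H\geq1$, the field $K$ has $O(H^r)$ units of height at most $H$.
\item[(U3)] If $K$ is primitive, then $\ln|\Disc(K)|=O(X^{1/r})$.
\end{itemize}
For (U3), note that some unit of infinite order has height $O(X^{1/r})$, and that any such unit generates $K$. In particular, there are only finitely many such primitive fields of each degree.

For a lower bound, we use a variant of the construction of Ankeny, Brauer, and Chowla \cite{ABC}.

\begin{proposition}\label{many}
Fix a signature $(r_1,r_2)$ with $r\geq1$. There is a constant $c'>0$ such that, for all large $X$, at least $\exp(c'X^{1/r})$ nonisomorphic $S_n$-fields of this signature have regulator at most $X$.
\end{proposition}

\begin{proof}
Fix monic polynomials $q_0,\ldots,q_r\in\Z[x]$, of which $r_1$ are linear and $r_2$ are quadratic with nonreal roots, such that $Q=q_0\cdots q_r$ has $n-1$ distinct nonzero critical values. The last condition is Zariski open and nonempty, so it can be met over $\Q$, and then over $\Z$ by rescaling $x$. Let $d_i=\deg q_i$. For a positive integer $t$, let $\theta$ be a root of the monic integer polynomial
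$$F_t(x)=t^nQ(x/t)+1,$$
and put $K_t=\Q(\theta)$.

The polynomial $Q(x)-s$ has Galois group $S_n$ over $\Qbar(s)$ \cite[\S4.4]{Se}, and its splitting field is unramified at $s=0$. The extension defined by $s=-t^{-n}$ is totally ramified there. Hence $F_t$ has group $S_n$ over $\Q(t)$ when $t$ is an indeterminate. By Hilbert's irreducibility theorem, $K_t$ is an $S_n$-field for all but $o(Y)$ of the integers $t\leq Y$.

As $t\to\infty$, the conjugates of $\theta/t$ tend to the roots of $Q$, which are simple. So if $t$ is large and $F_t$ is irreducible, then $K_t$ has signature $(r_1,r_2)$, and its archimedean places correspond to $q_0,\ldots,q_r$. The algebraic integers $\eta_i=t^{d_i}q_i(\theta/t)$ have product $-1$, so they are units. At the $j$th place, $\eta_i$ has size $\asymp t^{d_i}$ for $i\neq j$, and hence $\eta_j$ has size $\asymp t^{d_j-n}$. Thus
$$\ln|\eta_i|_j=(d_i-n\delta_{ij})\ln t+O(1).$$
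The matrix $(d_i-n\delta_{ij})_{1\leq i,j\leq r}$ has determinant $\pm n^{r-1}d_0\neq0$. Therefore $\eta_1,\ldots,\eta_r$ are independent for large $t$, and
\begin{equation}\label{reg}
\Reg(K_t)=O((\ln t)^r).
\end{equation}

Next we show that a given field of degree $n$ arises from only $O((\ln Y)^r)$ integers $t\leq Y$. By (U2), it contains $O((\ln Y)^r)$ candidates $\eta$ for the unit $\eta_1$. The characteristic polynomial of $\eta_1$ is $\Phi(t,x)$ for a fixed $\Phi\in\Z[t,x]$, and each of its roots tends to $0$ or $\infty$ as $t\to\infty$. So for each $\eta\neq0$, the polynomial $\Phi(t,\eta)$ in $t$ is nonzero, and it has $O(1)$ roots.

We thus obtain $\gg Y/(\ln Y)^r$ fields of regulator $O((\ln Y)^r)$. Taking $\ln Y$ to be a small multiple of $X^{1/r}$ gives the result.
\end{proof}

\section{Proof of Theorems~\ref{density} and \ref{count}}

Let $K$ be a minimal exception at $p$, of degree $n$ and regulator at most $X$. Let $L\subset\Qbar$ be its Galois closure, and put $G=\Gal(L/\Q)$, $J=\Gal(L/K)$, and $U=\cO_L^\times\otimes\Q$. For each irreducible $\Q[G]$-module $V$, let $e_V\in\Q[G]$ be the corresponding central idempotent, and let $U_V=e_VU$. The map
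$$\lambda:U\otimes\C_p\to\C_p^G,\qquad \varepsilon\otimes1\mapsto(\log\sigma\varepsilon)_{\sigma\in G},$$
has $G$-stable kernel. For a subgroup $J'\subset G$, Leopoldt's conjecture holds for $L^{J'}$ if and only if $\lambda$ is injective on $U^{J'}\otimes\C_p$.

We first isolate a part of the unit group that causes the failure and that determines $L$.

\begin{lemma}\label{faithful}
There is a faithful irreducible $\Q[G]$-module $V$ such that $\lambda$ is not injective on $U_V^J\otimes\C_p$. If $b\in\cO_L^\times$ has infinite order and its image lies in $U_V$, then $L$ is the Galois closure of $\Q(b)$.
\end{lemma}

\begin{proof}
The idempotents $e_V$ preserve both $U^J$ and $\ker\lambda$, so $\lambda$ fails to be injective on $U_V^J\otimes\C_p$ for some $V$. Let $G_0$ be the kernel of the action of $G$ on $V$. Then $U_V^J\subset U^{JG_0}$, so the conjecture fails for the subfield $L^{JG_0}$ of $K$. Minimality gives $G_0\subset J$. Since $L$ is the Galois closure of $K$, the normal subgroup $G_0$ is trivial.

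An element of $G$ fixing every conjugate of $b$ acts trivially on a nonzero submodule of $U_V$. That submodule contains a copy of $V$, so the element is the identity.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{count}:}
With $V$ as in Lemma~\ref{faithful}, apply $\#G\cdot e_V\in\Z[G]$ to the fundamental units of $K$ given by (U1). From the resulting units, choose a basis $\varepsilon_1,\ldots,\varepsilon_s$ of $U_V^J$. These have height $O(X)$. The $p$-adic matrix $(\log\sigma\varepsilon_i)_{i,\sigma}$ has rank less than $s$. The real matrix $(\ln|\sigma\varepsilon_i|_\infty)_{i,\sigma}$ has rank $s$, by Dirichlet's unit theorem. So there are $\sigma_1,\ldots,\sigma_s\in G$ such that
\begin{equation}\label{dets}
\det(\log\sigma_j\varepsilon_i)=0\quad\mbox{and}\quad\det(\ln|\sigma_j\varepsilon_i|_\infty)\neq0.
\end{equation}

Let $\Gamma$ be the group generated by the $\sigma_j\varepsilon_i$. Its image lies in $U_V$, and its rank $N$ satisfies $1\leq N\leq n!$. Take a basis $u_1,\ldots,u_N$ as in Lemma~\ref{units}, and write
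$$\sigma_j\varepsilon_i=\zeta_{ij}\prod_{k=1}^Nu_k^{a_{ijk}},$$
where the $\zeta_{ij}$ are roots of unity. The lemma gives $a_{ijk}=O(X)$. It also gives $h(u_k)=O(X)$, because each $u_k$ occurs with a nonzero exponent in at least one of these expressions. Define
$$f(Z_1,\ldots,Z_N)=\det\Bigl(\sum_ka_{ijk}Z_k\Bigr)_{1\leq i,j\leq s}.$$
This polynomial is homogeneous of degree $s<n$. By (\ref{dets}), it vanishes at $(\log u_k)_k$ but not at $(\ln|u_k|_\infty)_k$; in particular, $f\neq0$. As $K$ varies, there are at most $(2X)^{O(1)}$ possibilities for the pair $(N,f)$.

Let $\cO$ be the ring of integers of the closure of $L$ in $\C_p$, and let $M\leq p^{5\cdot n!}$ be the order of $(\cO/p^5)^\times$. Since $f$ is homogeneous, the point $v=(u_1^M,\ldots,u_N^M)$ satisfies (\ref{defS}) with $d=n!$ and $H=O(p^{5\cdot n!}X)$.

We now apply Theorem~\ref{points} to each possible pair $(N,f)$. We obtain a set $\mathcal B$ of at most $(pX)^{O(1)}$ algebraic numbers, depending only on $n$, $p$, and $X$, such that for every $K$ as above we have
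$$b=v_1^{a_1}\cdots v_N^{a_N}\in\mathcal B$$
for some nonzero $a\in\Z^N$. The $u_k$ are multiplicatively independent, so $b$ is an element of $\Gamma$ of infinite order. By Lemma~\ref{faithful}, $b$ determines $L$. Since $L$ has $O(1)$ subfields, the theorem follows. {$\Box$ \vspace{2 ex}}

\noindent{\bf Proof of Theorem~\ref{density}:}
Each of the two families has finitely many members of regulator at most $X$, by (U3). For large $X$ it has at least $\exp(c'X^{1/r})$ such members, by Proposition~\ref{many}. Every exception in either family is minimal, so by Theorem~\ref{count} the proportion of exceptions is at most
$$(pX)^c\exp(-c'X^{1/r}),$$
which tends to $0$ as $X\to\infty$. {$\Box$ \vspace{2 ex}}

\section{Proofs of the corollaries}

\noindent{\bf Proof of Corollary~\ref{allp}:}
By (U3), there is a constant $C$ such that every primitive field in question with $\Reg(K)\leq X$ has $|\Disc(K)|\leq\exp(CX^{1/r})$. Put $P=\exp(\kappa CX^{1/r})$. By Theorem~\ref{count}, at most $P(PX)^c$ of these fields violate the conjecture at some prime $p\leq P$. If $\kappa C(c+1)<c'$, this is $o(\exp(c'X^{1/r}))$, and Proposition~\ref{many} gives the result. {$\Box$ \vspace{2 ex}}

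\noindent{\bf Proof of Corollary~\ref{zp}:}
By class field theory, the number of independent $\Z_p$-extensions of $K$ is $n-{\rm rank}(\log\sigma_j\varepsilon_i)$. This equals $r_2+1$ when Leopoldt's conjecture holds. For totally real $K$, Colmez \cite{Co} proved that the $p$-adic zeta function has a simple pole at $s=1$ exactly when the conjecture holds. Both parts thus follow from Theorem~\ref{density}. {$\Box$ \vspace{2 ex}}

\noindent{\bf Proof of Corollary~\ref{cubic}:}
These are the fields $K_t$ in the proof of Proposition~\ref{many}, with $Q=x^3-x$. For $t\geq2$, the polynomial $F_t=x^3-t^2x+1$ is irreducible and has three real roots. By (\ref{reg}) and Theorem~\ref{count}, at most $(p\ln Y)^{O(1)}$ of the fields $K_t$ with $t\leq Y$ are exceptions at $p$. We showed in that proof that each field arises from $O((\ln Y)^2)$ values of $t$. {$\Box$ \vspace{2 ex}}

\end{document}
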